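\documentclass[reqno,centertags,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rl}{\overline{\rho}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
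\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[The zero dispersion limit of the periodic DNLS]
{The zero dispersion limit of the derivative nonlinear Schr\"odinger
equation with periodic boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the weak limit of $|u|^2$ as $\eps\to0$ for the equation
$\partial_t u-i\eps\partial_x^2u=-\partial_x(|u|^2u)$ on the circle. The result
holds for every initial datum in $H^1(\T)$ and for all times, including those
after the formal limit has developed shocks. Equivalently, it describes
solutions of the periodic derivative nonlinear Schr\"odinger equation of very
large amplitude. The limit is given by a monotone singular integral equation. It
obeys a maximum principle and relaxes to its mean value as $|t|\to\infty$. The
proof rests on a trace inequality and on the subharmonicity of the transfer
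matrix, and it needs no inverse spectral theory.
\end{abstract}

\maketitle

\section{Introduction and main result}\label{sect:main}
\noindent
This paper is concerned with the Cauchy problem
\begin{equation}\label{eq:dnls}
\begin{split}
\partial_t u-i\eps\partial_x^2u&=-\partial_x(|u|^2u)\quad\text{in }\R\times\T,\\
u(0)&=u_0^\eps\in H^1(\T),
\end{split}
\end{equation}
where $\T=\R/2\pi\Z$ and $0<\eps\leq1$. For $\eps=1$ this is the derivative
nonlinear Schr\"odinger (DNLS) equation. If $u$ solves \eqref{eq:dnls}, then
$\eps^{-1/2}u(t/\eps,x)$ solves the DNLS equation, so $\eps\to0$ is also the limit
of large data. The goal is to identify this limit for general data and for all
times.

Herr \cite{He06} proved that the periodic DNLS equation is locally well-posed in
$H^s(\T)$ for $s\geq\frac12$, and globally well-posed for $s\geq1$ if the mass is
small. The admissible mass was raised to $4\pi$ by Mosincat and Oh
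\cite{MO15,Mo17}, and below this mass Killip, Ntekoume and Vi\c{s}an \cite{KNV23}
reached $s=\frac16$. Recently, Bahouri and Perelman \cite{BP26} established
global well-posedness in $H^1(\T)$ without any restriction on the mass. Thus
large solutions exist for all times, and one can ask what they look like.

The ansatz $u=\sqrt\rho\,e^{iS/\eps}$, $k=\partial_xS$ leads formally to the system
\begin{equation}\label{eq:formal}
\partial_t\rho+\partial_x\big(\tfrac32\rho^2+2\rho k\big)=0,\qquad
\partial_tk+\partial_x\big(k^2+\rho k\big)=0.
\end{equation}
For data independent of $\eps$ we have $k=0$, and \eqref{eq:formal} is the Burgers
equation. Hence every non-constant profile $|u_0|^2$ steepens into a shock. The
limit before the shock was studied by Desjardins, Lin and Tso \cite{DLT00}.
Afterwards one expects rapid oscillations, which are described formally by Whitham
theory, see \cite{IK17}. For a closely related equation on the line, DiFranco and
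Miller \cite{DM08} carried out the spectral analysis of a special family of data.

The model for results beyond the shock time is the work of Lax and Levermore
\cite{LL83} on the KdV equation. It was carried over to periodic data by Venakides
\cite{Ve87} and to the defocusing cubic Schr\"odinger equation by Jin, Levermore
and McLaughlin \cite{JLM99}. This approach goes through inverse spectral theory. It
imposes conditions on the shape of the datum, and it replaces the spectral data by
their semiclassical approximations. For the Benjamin--Ono equation, general data
can be treated by means of an explicit solution formula \cite{Ge24}. We have no such
formula for \eqref{eq:dnls}, and its spectral problem is not self-adjoint. We are
not aware of any earlier result on the limit of \eqref{eq:dnls} after the shock time.

We consider the following data.
\begin{definition}\label{def:data}
The family $(u_0^\eps)$ is \emph{admissible} if $u_0^\eps=A^\eps e^{iS^\eps/\eps}$, where
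$A^\eps\in H^1(\T)$, the phase $S^\eps$ is real and Lipschitz with
$S^\eps(\cdot+2\pi)-S^\eps\in2\pi\eps\Z$, and the functions $A^\eps$ and
$k^\eps=\partial_xS^\eps$ are bounded in $BV(\T)$ and converge in $L^1(\T)$ to $A$ and
$k_0$, with $k_0\geq0$. We write $\rho_0=|A|^2$.
\end{definition}
In particular, every fixed $u_0\in H^1(\T)$ is admissible, with $k_0=0$. The limits
$\rho_0$ and $k_0$ may have jumps and infinitely many extrema. Let
$Q(y,s)=(s+\frac12k_0(y))^2+\rho_0(y)s$ and
\begin{equation}\label{eq:gn}
g(y,s)=\int_0^y\sqrt{|Q|}\;1_{\{Q<0\}}\,dy',\qquad
n(y,s)=\int_0^y\frac{|\partial_sQ|}{2\sqrt Q}\;1_{\{Q>0\}}\,dy',
\end{equation}
where $Q$ is evaluated at $(y',s)$. For almost every $s\in\R$ the set
$$\Gamma_s=\big\{(g(y,s),n(y,s))\mid y\in\R\big\}\subset\R^2$$
is a non-decreasing curve, typically a periodic staircase. Let $|D|$ be the Fourier
multiplier on $\R$ whose symbol is the absolute value. Our main result reads as follows.

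\begin{theorem}\label{thm:main}
Let $(u_0^\eps)$ be admissible and let $u^\eps$ be the global solution of
\eqref{eq:dnls}. For each $(t,x)\in\R^2$ there is exactly one real, continuous and
compactly supported function $f=f_{t,x}$ with $|D|f\in L^1(\R)$ and
\begin{equation}\label{eq:limit}
\big(f(s),\;x+4ts-|D|f(s)\big)\in\Gamma_s\quad\text{for almost every }s\in\R.
\end{equation}
The function
\begin{equation}\label{eq:rho}
\rl(t,x)=\frac2\pi\,\partial_x\int_{-\infty}^0f_{t,x}(s)\,\frac{ds}{|s|}
\end{equation}
is bounded, and
$$\lim_{\eps\to0}\int_x^{x'}|u^\eps(t,y)|^2\,dy=\int_x^{x'}\rl(t,y)\,dy$$
uniformly for $(t,x,x')$ in compact subsets of $\R^3$.
\end{theorem}

The second result describes the behavior for long times. Put
$$R=\esssup\,\tfrac12\Big(\rho_0+k_0+\sqrt{\rho_0(\rho_0+2k_0)}\Big),$$
so that $R=\esssup\rho_0$ if $k_0=0$.

\begin{theorem}\label{thm:long}
In the setting of Theorem \ref{thm:main}, let $I$ be an interval with $|I|\leq2\pi$.
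\begin{enumerate}
\item[(i)] We have $\limsup_{\eps\to0}\sup_{t\in\R}\int_I|u^\eps(t)|^2\leq R|I|$. If
$k_0=0$, then also $\liminf_{\eps\to0}\inf_{t\in\R}\int_I|u^\eps(t)|^2\geq|I|\essinf\rho_0$.
\item[(ii)] As $|t|\to\infty$, we have $\int_I\rl(t)\to\frac{|I|}{2\pi}\int_\T\rho_0$,
uniformly in $I$.
\item[(iii)] If $k_0=0$, $\rho_0$ is not constant and $|t|$ is large, then $u^\eps(t)$
does not converge in $L^2(\T)$ along any sequence $\eps\to0$.
\end{enumerate}
\end{theorem}

For the DNLS equation itself this means the following.
\begin{corollary}\label{cor:large}
Let $v_0\in H^1(\T)$ and let $v_B$ solve the DNLS equation with datum $Bv_0$. As
$B\to\infty$, the density $B^{-2}|v_B(t/B^2)|^2$ converges weakly, locally uniformly in
$t$, to the function \eqref{eq:rho} associated with $\rho_0=|v_0|^2$ and $k_0=0$. This
function takes values between $\min|v_0|^2$ and $\max|v_0|^2$, and it tends weakly to the
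mean value of $|v_0|^2$ as $|t|\to\infty$.
\end{corollary}

The curve $\Gamma_s$ is the graph of the subdifferential of a convex function $W_s$ with
$W_s(0)=0$. So \eqref{eq:limit} is the Euler--Lagrange equation of
$$\tfrac12\big\||D|^{\frac12}f\big\|_{L^2}^2+\int_\R W_s(f(s))-(x+4ts)f(s)\,ds,$$
which takes the place of the obstacle problem of \cite{LL83}. One can also read
\eqref{eq:limit} as an equation for the initial position $y(s)$ of the spectral
component $s$. Formulas of this kind were proposed in generalized hydrodynamics by
Doyon, Spohn and Yoshimura \cite{DSY18}.

Two limitations should be pointed out. We determine weak limits, not the shape of the
individual oscillations. Moreover, we need $k_0\geq0$, while \eqref{eq:formal} has real
characteristic speeds in the larger region $\rho+2k\geq0$. We have no result for data with
$k_0<0$.

Let us explain where \eqref{eq:limit} comes from. The Lax pair provides a transfer matrix
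$T(P,P';z)$ between any two points of space-time. The quantity $\eps\log\|T(P,P';z)\|$ is a
pseudo-metric in $(P,P')$ and a subharmonic function of $z\in\C$. A trace inequality
bounds it in terms of the mass. For admissible data this inequality is asymptotically an
equality, and by conservation it remains one at all times. This replaces
self-adjointness. It forces the limit of the pseudo-metric to have the form
$|\phi_P(z)-\phi_{P'}(z)|$, with $\phi_P$ harmonic off the real axis. For $P'$ on the
initial line, $\phi_{P'}$ is explicit. The subharmonicity of all the functions
$|\phi_P-\phi_{P'}|$ across the real axis then acts like the family of entropy conditions
of Kruzhkov \cite{Kr70}, and it amounts to \eqref{eq:limit}.

The paper is organized as follows. Section \ref{sect:lax} introduces the transfer matrix,
and Section \ref{sect:data} computes its growth at time zero. Section \ref{sect:est}
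contains the two main estimates, at equal and at different times. In Section
\ref{sect:limit} we solve \eqref{eq:limit}, and in Section \ref{sect:proofs} we prove the
results stated above. The appendices supply the trace inequality and two facts on
subharmonic functions.

\subsection*{Notation}
We write $z=\xi+i\eta$, $\lb z\rb=(1+|z|^2)^{1/2}$, $\C_+=\{\eta>0\}$,
$h_\pm=\max\{\pm h,0\}$ and $\sigma_3=\operatorname{diag}(1,-1)$. Matrices carry the
operator norm. Constants $c$ may change from line to line and do not depend on $\eps$, in
contrast to constants $c_\eps$.

The Poisson integral of a function or measure $f$ on $\R$ is
$$\cP f(z)=\frac1\pi\int_\R\frac{|\eta|f(s)}{|s-z|^2}\,ds.$$
It is even in $\eta$, and $\Delta\cP f=-2(|D|f)(\xi)\,\delta(\eta)$.

A sequence of subharmonic functions on a domain which is locally bounded above, and does
not tend to $-\infty$ locally uniformly, has a subsequence converging in $L^1_\loc$ and
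almost everywhere to a subharmonic function \cite[Theorem 4.1.9]{Ho90}. We use this
without further comment, as well as the fact that two subharmonic functions which agree
almost everywhere are equal.

\section{The transfer matrix}\label{sect:lax}
By \cite[Theorem 1]{BP26} the problem \eqref{eq:dnls} is globally well-posed in $H^1(\T)$,
and by \cite[Theorem 1.1]{He06} smooth data have smooth solutions. All our claims reduce
to claims about sequences $u^\eps(t_\eps)$ in $L^2(\T)$. By continuous dependence we may
therefore mollify $A^\eps$ and $S^\eps$ at a sufficiently fine scale, which preserves
admissibility. From now on $u=u^\eps$ is smooth, and we regard it as a function on $\R^2$.
The mass is conserved, so
\begin{equation}\label{eq:mass}
\int_\T|u^\eps(t)|^2=\int_\T|A^\eps|^2\to\int_\T\rho_0.
\end{equation}

Let $z=\kappa^2$. According to Kaup and Newell \cite{KN78}, the equation \eqref{eq:dnls} is
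the compatibility condition of the system $\eps\psi_x=U\psi$, $\eps\psi_t=V\psi$, where
\begin{equation}\label{eq:lax}
U=-iz\sigma_3+\kappa\begin{pmatrix}0&u\\-\overline u&0\end{pmatrix},\qquad
V=(2z-|u|^2)U+i\eps\kappa\begin{pmatrix}0&u_x\\ \overline u_x&0\end{pmatrix}.
\end{equation}
For $P,P'\in\R^2$ the transfer matrix $T(P,P')$ is defined by $\psi(P)=T(P,P')\psi(P')$ for
all solutions $\psi$. It is entire in $\kappa$ and has determinant one. It belongs to
$SU(2)$ for $z>0$ and to $SU(1,1)$ for $z<0$. The monodromy matrices
$M_P=T(P+(0,2\pi),P)$ satisfy $M_PT(P,P')=T(P,P')M_{P'}$, so their trace $\tr M$ does not
depend on $P$. We abbreviate $P_y=(0,y)$.

\begin{definition}
We set $d^\eps(P,P';z)=\eps\log\|T(P,P')\|$.
\end{definition}
Replacing $\kappa$ by $-\kappa$ conjugates $T$ by $\sigma_3$. Replacing $\kappa$ by
$\overline\kappa$ gives a matrix unitarily equivalent to $\overline T$. Hence $d^\eps$ is a
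continuous, non-negative, subharmonic function of $z\in\C$ which is even in $\eta$. It is
symmetric in $P,P'$ and satisfies the triangle inequality. If $P,P'$ are the endpoints of
$\{t\}\times I$, we also write $T_I$ and $d_I^\eps$, where $T_I$ maps from left to right.
Gronwall's inequality gives
\begin{equation}\label{eq:crude}
d^\eps_I(z)\leq|I||\eta|+|z|^{\frac12}\int_I|u(t)|.
\end{equation}

\begin{lemma}\label{lem:large_z}
For $K>0$ there exists $R_1$ with the following property. Let $u(t)=Ae^{iS/\eps}$ on
$I=[x,x']$, $|I|\leq2\pi$, where $A$ and $k=S'$ are smooth with $BV(I)$-norm at most $K$.
For $|z|\geq R_1$ let
\begin{equation}\label{eq:p}
p=-i\sqrt{(z+k/2)^2+|A|^2z}=-i\big(z+\tfrac12(k+|A|^2)\big)+O(|z|^{-1})
\end{equation}
and $\Lambda=\int_Ip$. If in addition $\eta\geq0$, then $\Real p=\eta(1+O(|z|^{-2}))$ and
$$T_I=e^{iS(x')\sigma_3/2\eps}\Big(e^{\Lambda\sigma_3/\eps}
+O\big(|z|^{-\frac12}e^{\Real\Lambda/\eps}\big)\Big)e^{-iS(x)\sigma_3/2\eps}.$$
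The implicit constants depend only on $K$.
\end{lemma}
\begin{proof}
The function $p$ is imaginary for real $z$ and $\partial_zp=-i+O(|z|^{-2})$, which gives the
first claim. The substitution $\psi=e^{iS\sigma_3/2\eps}\chi$ leads to
\begin{equation}\label{eq:gauged}
\eps\chi_x=\begin{pmatrix}-i(z+k/2)&\kappa A\\-\kappa\overline A&i(z+k/2)\end{pmatrix}\chi.
\end{equation}
This matrix equals $pE\sigma_3E^{-1}$, where
\begin{equation}\label{eq:E}
E=1+\frac{\kappa}{i(z+k/2)-p}\begin{pmatrix}0&A\\ \overline A&0\end{pmatrix}.
\end{equation}
Thus $E^{-1}\chi$ solves the system with matrix $p\sigma_3/\eps-E^{-1}E_x$. Both $E-1$ and
$\int_I\|E^{-1}E_x\|$ are $O(|z|^{-1/2})$. Since $\Real p\geq0$, Duhamel's formula proves
the claim.
\end{proof}

The next lemma is a consequence of the trace formula for the mass from
\cite{BP22,HKV23}. Because our potentials have jumps, we include the proof in Appendix
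\ref{app:trace}.

\begin{lemma}\label{lem:trace}
Let $|I|\leq2\pi$. Put $F_I^\eps(s)=\eps\log|(T_I)_{11}(s)|\geq0$ for $s<0$ and
$F_I^\eps(s)=0$ for $s\geq0$. Then
$$\frac2\pi\int_\R F_I^\eps(s)\frac{ds}{|s|}\leq\int_I|u(t)|^2,\qquad
d^\eps_I\leq|I||\eta|+\cP F_I^\eps+\eps\log2.$$
\end{lemma}

\section{The initial data}\label{sect:data}
Let $\rho,k\geq0$ be constants. The polynomial $Q(z)=(z+k/2)^2+\rho z$ has the roots
$$r_\pm=\tfrac12\big(-\rho-k\pm\sqrt{\rho(\rho+2k)}\big)\leq0.$$
So $p=-i\sqrt Q$ extends holomorphically to $\C\setminus[r_-,r_+]$, and on $\C_+$
$$\Real p=\eta+\cP G,\qquad G=\sqrt{|Q|}\,1_{\{Q<0\}}\leq\sqrt{\rho|s|}.$$
The normal derivative of $\Real p$ on the real axis is
$N=1_{\{Q>0\}}|Q'|/(2\sqrt Q)$, and $N\geq1$ where $Q>0$. We also have
\begin{equation}\label{eq:dp}
|\partial_zp|\leq1+|r_-|^{\frac12}\big(|z-r_-|^{-\frac12}+|z-r_+|^{-\frac12}\big)
\end{equation}
and, by an elementary integration,
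\begin{equation}\label{eq:saturate}
\frac2\pi\int_\R G(s)\frac{ds}{|s|}=\big(\sqrt{|r_-|}-\sqrt{|r_+|}\big)^2=\rho+k-|k|=\rho.
\end{equation}
The last equality is the reason for the hypothesis $k_0\geq0$.

Now we insert $(\rho_0(y),k_0(y))$ and integrate in $y$. The integrals of $G$ and $N$ are
the functions \eqref{eq:gn}. Define
$$\phi_y=y|\eta|+\cP g(y,\cdot),\qquad\ell=\phi_{2\pi},\qquad
g_*=g(2\pi,\cdot),\qquad n_*=n(2\pi,\cdot).$$
The preceding formulas and Fubini's theorem give the following lemma.

\begin{lemma}\label{lem:data}
\begin{enumerate}
\item[(i)] The function $\phi_y$ is continuous on $\C$, belongs to $W^{1,3}_\loc$, and
$\Delta\phi_y=2n(y,\xi)\delta(\eta)$. Moreover, $\phi_{y+2\pi}=\phi_y+\ell$, and
$\phi_{y'}-\phi_y\geq(y'-y)|\eta|$ for $y'\geq y$.
\item[(ii)] The function $g_*$ is supported in $[-R,0]$ and bounded by $c|s|^{1/2}$, the
function $n_*$ belongs to $L^{3/2}_\loc$, and
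$\frac2\pi\int g_*\frac{ds}{|s|}=\int_\T\rho_0$.
\item[(iii)] For almost every $s$, the functions $g(\cdot,s)$ and $n(\cdot,s)$ are continuous
and non-decreasing, and their sum maps $\R$ onto $\R$. The curve $\Gamma_s$ contains the
origin and is invariant under translation by $(g_*(s),n_*(s))$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:initial}
For $z\in\C_+$ and $y<y'$ we have
\begin{equation}\label{eq:upper}
\limsup_{\eps\to0}d^\eps(P_{y'},P_y;z)\leq\phi_{y'}(z)-\phi_y(z).
\end{equation}
Furthermore, $\eps\log|\tr M|\to\ell$ in $L^1_\loc(\C_+)$.
\end{lemma}
\begin{proof}
Approximate $(A,k_0)$ in $L^1(y,y')$ by uniformly bounded step functions
$(\tilde A,\tilde k)$ with $\tilde k\geq0$. On each step, the matrix \eqref{eq:gauged} with
these coefficients has eigenvalues $\pm\tilde p$ with $\Real\tilde p\geq\eta$. So it has an
eigenbasis whose condition number is at most $c(z)$. If there are $J$ steps, Gronwall's
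inequality in these bases gives
$$d^\eps(P_{y'},P_y;z)\leq\int_y^{y'}\Real\tilde p
+c(z)\big(\|A^\eps-\tilde A\|_{L^1}+\|k^\eps-\tilde k\|_{L^1}+\eps J\big).$$
We let $\eps\to0$ and then refine the approximation to obtain \eqref{eq:upper}.

By \eqref{eq:crude}, the subharmonic functions $\eps\log|\tr M|$ are locally bounded above.
By Lemma \ref{lem:large_z}, they converge to $\ell$ at all points of $\C_+$ of sufficiently
large modulus. By \eqref{eq:upper}, each of their limit points is at most $\ell$. Since
$\ell$ is harmonic in $\C_+$, the maximum principle shows that each limit point equals $\ell$.
\end{proof}

\section{Estimates for the transfer matrix}\label{sect:est}
The first estimate holds at arbitrary times.

\begin{proposition}\label{prop:space}
Let $\eps\to0$ along a sequence, let $t_\eps\in\R$, and let $I_\eps$ be intervals of length
at most $2\pi$ converging to $I$. Let $J_\eps$ be the adjacent interval which completes
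$I_\eps$ to a period, with limit $J$. Along a subsequence there are functions
$f_I,f_J\geq0$ with $f_I+f_J=g_*$ such that, at time $t_\eps$,
$$\int_{I_\eps}|u^\eps(t_\eps)|^2\to\frac2\pi\int_\R f_I\frac{ds}{|s|},\qquad
d^\eps_{I_\eps}\to|I||\eta|+\cP f_I\quad\text{a.e. and in }L^1_\loc(\C),$$
and likewise for $J$. Moreover,
\begin{equation}\label{eq:monodromy}
\limsup_{\eps\to0}\,\sup_{P\in\R^2}\eps\log\|M_P(z)\|\leq\ell(z)\quad\text{for all }z\in\C_+.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $\eps\log|\tr M|\to\ell$ almost everywhere in $\C_+$. By Lemma
\ref{lem:trace} we may also assume that the measures $F^\eps_{I_\eps}ds/|s|$ and
$F^\eps_{J_\eps}ds/|s|$ converge vaguely on $(-\infty,0)$ to measures $m_I$ and $m_J$. The
kernel $|s|\eta/|s-z|^2$ vanishes at $s=0$ and at $s=-\infty$. Therefore
\begin{equation}\label{eq:limsup}
\limsup d^\eps_{I_\eps}\leq|I|\eta+\cP(|s|m_I)\quad\text{in }\C_+,
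\end{equation}
and the same holds for $J$. On the other hand,
\begin{equation}\label{eq:lower}
d^\eps_{I_\eps}+d^\eps_{J_\eps}\geq\eps\log|\tfrac12\tr M|\to2\pi\eta+\cP g_*
\quad\text{a.e. in }\C_+.
\end{equation}
Hence $\cP(|s|(m_I+m_J))\geq\cP g_*$. Letting $\eta\to0$, we find
$m_I+m_J\geq g_*\,ds/|s|$. Together with Lemma \ref{lem:data}(ii), Lemma \ref{lem:trace} and
\eqref{eq:mass}, this gives
$$\int_\T\rho_0\leq\frac2\pi\big(m_I(\R)+m_J(\R)\big)
\leq\liminf\int_{I_\eps}|u^\eps|^2+\liminf\int_{J_\eps}|u^\eps|^2\leq\int_\T\rho_0.$$
So equality holds throughout. Thus $m_I=f_I\,ds/|s|$ and $m_J=f_J\,ds/|s|$ with
$f_I+f_J=g_*$, and the masses converge as claimed. The convergence of $d^\eps_{I_\eps}$ and
$d^\eps_{J_\eps}$ follows from \eqref{eq:limsup}, \eqref{eq:lower} and \eqref{eq:crude}.
Finally, \eqref{eq:monodromy} follows from \eqref{eq:limsup} with $|I_\eps|=2\pi$, because
the times and intervals were arbitrary.
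\end{proof}

The second estimate compares different times. The matrix $V$ contains $\eps u_x$ and
$|u|^2u$, for which we have no bounds uniform in $\eps$. We therefore argue by the maximum
principle in $z$.

\begin{proposition}\label{prop:time}
For $P=(t,x)$ and $y$ in bounded sets there exists $c>0$, such that for all $\eps$ and $z$
$$d^\eps(P,P_y;z)\leq|\eta|\,|x-y+4t\xi|+c\lb z\rb^{\frac78}.$$
\end{proposition}
\begin{proof}
Write $T=T(P,P_y)$, $d=d^\eps(P,P_y;\cdot)$ and $\theta=z(x-y)+2tz^2$, so that
$\Imag\theta=\eta(x-y+4t\xi)$. By symmetry we may assume $\eta\geq0$. We apply Lemma
\ref{lem:large_z} to the initial data on a full period and put $w=\Lambda/\eps$. For
$|z|\geq R_1$ this gives
\begin{equation}\label{eq:tr}
\tr M=\pm(e^w+e^{-w})+O\big(|z|^{-\frac12}e^{\Real w}\big),\qquad
\partial_z\Lambda=-2\pi i+O(|z|^{-2}).
\end{equation}
We will enlarge $R_1$ several times, independently of $\eps$. Let
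$$\Omega=\big\{|z|>R_1,\ \eta>|z|^{-\frac18}\big\},\qquad\Sigma=\overline{\C_+}\setminus\Omega.$$
On $\Sigma$ we have $|\Imag\theta|\leq c\lb z\rb^{7/8}$.

\smallskip\noindent\emph{Step 1: Spectral projections.}
On $\overline\Omega$ we have $\Real w\geq|z|^{-1/8}$. Let $\mu$ be an eigenvalue of $\pm M$
with $|\mu|\geq1$, with the sign from \eqref{eq:tr}. The identity
$$(\mu-e^w)(1-\mu^{-1}e^{-w})=\mu+\mu^{-1}-e^w-e^{-w}$$
shows that $|\mu|=e^{\Real w}(1+O(|z|^{-3/8}))$. Consequently $|\mu|>1$,
$$\eps\log|\mu|=2\pi\eta+O(|z|^{-\frac38})\quad\text{and}\quad
|\mu|-|\mu|^{-1}\geq c^{-1}|z|^{-\frac18}e^{\Real w}.$$
Let $\Pi^+$ and $\Pi^-$ be the spectral projections of $M_{P_y}$ for the larger and the
smaller eigenvalue. They are holomorphic in $\kappa$. Since $\|M_{P_y}\|\leq ce^{\Real w}$,
they satisfy $\|\Pi^\pm\|\leq c|z|^{1/8}$. The functions
$$h^\pm=\eps\log\|T\Pi^\pm\|\mp\Imag\theta$$
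are subharmonic in $\Omega$ and continuous on $\overline\Omega$, and there
\begin{equation}\label{eq:split}
d\leq|\Imag\theta|+\max\{h^+,h^-\}+\log2.
\end{equation}

\smallskip\noindent\emph{Step 2: Bounds for fixed $\eps$.}
Let $y_*=x+4t\xi$, so that $\Imag\theta=\eta(y_*-y)$. Along the segment from $P_{y_*}$ to $P$,
parametrized by time, $\psi$ solves the system with matrix $\eps^{-1}(V-4\xi U)$, and
$$V-4\xi U=-(2\overline z+|u|^2)U+O_\eps(|z|^{\frac12}).$$
We conjugate by the matrix \eqref{eq:E} with $A=u$ and $k=0$. Its derivative along the
segment is $O_\eps(|z|^{1/2})$. By \eqref{eq:p},
$$-(2\overline z+|u|^2)p=\tfrac i2\big|2z+|u|^2\big|^2+O_\eps(1),$$
which is imaginary up to a bounded error. Hence $d^\eps(P,P_{y_*};z)\leq c_\eps\lb z\rb^{1/2}$.

By Lemma \ref{lem:large_z}, an interval of length $a\leq2\pi$ at time zero contributes at
most $a\eta+c|z|^{-1/2}$ to $d^\eps$. Since $|y_*-y|\leq c\lb z\rb$, we obtain
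\begin{equation}\label{eq:soft1}
d\leq c_\eps\lb z\rb^{\frac78}\quad\text{on }\Sigma.
\end{equation}
For $z\in\Omega$ write $y_*-y=2\pi j+a$ with $j\in\Z$ and $0\leq\pm a<2\pi$. Then
$T\Pi^\pm=T(P,P_{y_*})T(P_{y+a},P_y)M_{P_y}^j\Pi^\pm$, and Step 1 yields
\begin{equation}\label{eq:soft2}
h^\pm\leq c_\eps|z|^{\frac58}\quad\text{in }\Omega.
\end{equation}

\smallskip\noindent\emph{Step 3: A uniform bound on the real axis.}
Let $z_0\in\Sigma$ with $|z_0|>2R_1$, and put $s_0=\Real z_0$ and $r=|z_0|^{-1/8}$. We claim
that $d\leq c|z_0|^{1/2}$ on a set $\mathcal E\subset[s_0-r,s_0+r]$ of measure at least $r$.
If $s_0>0$, then $d=0$ on the whole interval.

Let $s_0<0$. On the interval, $w$ is imaginary, and $|\partial_sw|$ lies between $\pi/\eps$
and $3\pi/\eps$. So the set $\mathcal E$ where $\dist(\Imag w,\pi\Z)\geq r/10$ has measure at
least $r$. On $\mathcal E$, the trace is real and $|\tr M|\leq2-r^2/c$ by \eqref{eq:tr}. Thus
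the eigenvalues of $M$ lie on the unit circle, at distance at least $r/c$ from each other.

The two eigenvectors of $M_{P_y}$ are orthogonal for the form $\lb\sigma_3\cdot,\cdot\rb$. So
the spectral projection $\Pi$ onto an eigenvector $v$ has norm
$|v|^2/|\lb\sigma_3v,v\rb|$. The same is true for the eigenvector $Tv$ of $M_P$ and its
projection $\Pi'$. Because $T$ preserves the form,
$$\|T\Pi\|^2=\|\Pi\|\,\|\Pi'\|\leq cr^{-2}\|M_{P_y}\|\,\|M_P\|.$$
Now \eqref{eq:crude} and \eqref{eq:mass} prove the claim.

\smallskip\noindent\emph{Step 4: Conclusion.}
For $L\geq1$ let $\omega(z)=\Real(L+|\eta|-i\xi)^{7/8}$. This function is harmonic in $\C_+$
and comparable to $(L+|z|)^{7/8}$. Let $c_0$ be the constant of Lemma \ref{lem:two}. We fix
$L$ so large that $\sup\omega\leq(1+c_0)\inf\omega$ on every disc of radius $8R_1$. By
\eqref{eq:soft1},
$$X=\sup_\Sigma d/\omega<\infty.$$
On $\partial\Omega$ we have $h^\pm\leq(X+c)\omega$. By \eqref{eq:soft2} and the maximum
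principle, this holds throughout $\Omega$. In view of \eqref{eq:split} and the symmetry,
\begin{equation}\label{eq:X}
d\leq|\Imag\theta|+(X+c)\omega\quad\text{on }\C.
\end{equation}
Let $z_0\in\Sigma$. If $|z_0|>2R_1$, we apply Lemma \ref{lem:two} with $s_0,r,\mathcal E$ from
Step 3. Otherwise we take $s_0=0$, $r=2R_1$ and $\mathcal E=[0,r]$. In both cases
$|\Imag\theta|\leq c\,\omega(z_0)$ on the disc $|z-s_0|\leq4r$, so \eqref{eq:X} gives
$$d(z_0)\leq\big((1-c_0)(1+c_0)X+c\big)\omega(z_0).$$
Hence $X\leq c$, and \eqref{eq:X} is the assertion.
\end{proof}

\section{The limit problem}\label{sect:limit}
Throughout this section, $\eps\to0$ along a sequence for which $\eps\log|\tr M|\to\ell$ almost
everywhere in $\C_+$. Fix a point $z$ where this holds. Since $\ell(z)>0$, the monodromy
matrices have eigenvalues $\mu^{\pm1}$ with $\eps\log|\mu|\to\ell(z)$. Let $\psi^\pm$ be
solutions of the Lax pair with $M_P\psi^\pm(P)=\mu^{\pm1}\psi^\pm(P)$ and $|\psi^\pm(P_0)|=1$. We
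set
$$\phi^\eps(P;z)=\eps\log|\psi^+(P)|.$$

\begin{lemma}\label{lem:axis}
For such $z$ we have $\phi^\eps(P_y;z)\to\phi_y(z)$ for all $y$, and
$$d^\eps(P,P';z)=\big|\phi^\eps(P;z)-\phi^\eps(P';z)\big|+o(1)$$
uniformly in $P,P'\in\R^2$.
\end{lemma}
\begin{proof}
Let $T=T(P,P')$. Since $\|T\|=\|T^{-1}\|$, we have
$d^\eps(P,P')\geq|\phi^\eps(P)-\phi^\eps(P')|$. The two spectral projections $\Pi_P^\pm$ of $M_P$
have the norm
$$\|\Pi_P^\pm\|=\frac{|\psi^+(P)|\,|\psi^-(P)|}{|\det(\psi^+,\psi^-)|}\geq1,$$
where the determinant does not depend on $P$. By \eqref{eq:monodromy},
$\eps\log\|\Pi_P^\pm\|\to0$ uniformly in $P$. It follows that
$\eps\log|\psi^-(P)|=-\phi^\eps(P)+o(1)$. The reverse inequality now follows from
$$\|T\|\leq\sum_\pm\|T\Pi^\pm_{P'}\|=\sum_\pm\|\Pi^\pm_{P'}\|\frac{|\psi^\pm(P)|}{|\psi^\pm(P')|}.$$

For $0\leq y\leq2\pi$, \eqref{eq:upper} gives $\phi^\eps(P_y)\leq\phi_y+o(1)$ and
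$\eps\log|\mu|-\phi^\eps(P_y)\leq\ell-\phi_y+o(1)$. So $\phi^\eps(P_y)\to\phi_y$. For other $y$
we use $\psi^+(P_{y+2\pi})=\mu\psi^+(P_y)$.
\end{proof}

\begin{theorem}\label{thm:limit}
For each $P=(t,x)$ the problem \eqref{eq:limit} has exactly one solution $f=f_{t,x}$ in the
class of Theorem \ref{thm:main}. It satisfies $|f|\leq c(t,x)g_*$ and $|D|f\in L^{3/2}(\R)$. If
$P^\eps\to P$, then along a subsequence
\begin{equation}\label{eq:phi}
\phi^\eps(P^\eps;z)\to\eta(x+4t\xi)+\cP f_{t,x}(z)\quad\text{for almost every }z\in\C_+.
\end{equation}
\end{theorem}

\begin{proof}[Existence and convergence]
In this proof $y$ ranges over $2\pi\Q$, unless stated otherwise. By Proposition
\ref{prop:time} we may assume that, for all $y$, the functions $d^\eps(P^\eps,P_y;\cdot)$ converge
in $L^1_\loc(\C)$ and almost everywhere to subharmonic functions $d_y$, with
\begin{equation}\label{eq:growth}
0\leq d_y\leq|\eta|\,|x-y+4t\xi|+c(y)\lb z\rb^{\frac78}.
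\end{equation}

\smallskip\noindent\emph{Step 1: The interior.}
By Lemma \ref{lem:axis}, $|\phi^\eps(P^\eps)-\phi_y|\to d_y$ almost everywhere in $\C_+$. Taking
$y=0$ and $y=2\pi$, we see that $\phi^\eps(P^\eps)$ converges almost everywhere to a function
$\phi$. We extend it evenly and obtain
\begin{equation}\label{eq:dy}
d_y=|\phi-\phi_y|\quad\text{almost everywhere in }\C.
\end{equation}
In particular, $\phi$ is locally bounded in $\C$. On a compact subset of $\C_+$ we have
$\phi_y\to\pm\infty$ uniformly as $y\to\pm\infty$. So there $\phi=\phi_y+d_y$ for very negative
$y$, and $\phi=\phi_y-d_y$ for large $y$. Hence $\Delta\phi\geq0$ and $\Delta\phi\leq0$, and we may
take $\phi$ to be harmonic off the real axis. By Lemma \ref{lem:kato}, the functions
$(\phi-\phi_y)_\pm$ agree almost everywhere with subharmonic functions on $\C$.

\smallskip\noindent\emph{Step 2: Boundary values.}
Fix a bounded set and let $y>0$ be large. On a neighborhood of this set, $(\phi-\phi_y)_+$ is
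bounded uniformly in $y$, and it vanishes for $|\eta|\geq c/y$. The mean value inequality over
unit discs gives $\phi\leq\phi_y+c/y$. In the same way $\phi\geq\phi_{-y}-c/y$. Letting first
$\eta\to0$ and then $y\to\infty$, we find that $\phi$ has continuous boundary values zero on
$\R\setminus[-R,0]$. By reflection, $|\phi|\leq c|\eta|$ locally near this set.

Let $B$ be an open disc containing $[-R,0]$. For large $y$ we now have
$\phi_{-y}\leq\phi\leq\phi_y$ near $\partial B$. By the maximum principle for $(\phi-\phi_y)_+$ and
$(\phi-\phi_{-y})_-$, these inequalities hold in $B$. Therefore
\begin{equation}\label{eq:sandwich}
d_{-y}=\phi-\phi_{-y}\quad\text{and}\quad d_y=\phi_y-\phi\quad\text{almost everywhere in }B.
\end{equation}
Thus $d_y+d_{-y}=\phi_y-\phi_{-y}$ everywhere in $B$. Two upper semicontinuous functions with a
continuous sum are continuous. So $\phi$ extends continuously to $\C$, and $f=\phi|_\R$ satisfies
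$|f|\leq cg_*$.

\smallskip\noindent\emph{Step 3: Behavior at infinity.}
The function $\phi-\cP f$ is harmonic in $\C_+$, vanishes on $\R$ and grows at most quadratically.
Hence it equals $\eta(\alpha+\beta\xi)$ with $\alpha,\beta\in\R$. We fix $\xi$ and let
$\eta\to\infty$ in \eqref{eq:growth} and \eqref{eq:dy}. This gives
$$|\alpha+\beta\xi-y|\leq|x+4t\xi-y|,$$
which extends to all real $y$. The choice $y=x+4t\xi$ shows that $\alpha=x$ and $\beta=4t$. This
proves \eqref{eq:phi} with $f$ in place of $f_{t,x}$.

\smallskip\noindent\emph{Step 4: The boundary condition.}
We have $\Delta\phi=2\nu(\xi)\delta(\eta)$, where $\nu(s)=x+4ts-|D|f(s)$. By \eqref{eq:sandwich},
$n(-y,\cdot)\leq\nu\leq n(y,\cdot)$ on $B\cap\R$ for large $y$. Away from $[-R,0]$ the function
$|D|f$ is smooth and $O(s^{-2})$. So $|D|f\in L^1\cap L^{3/2}$.

Now let $y\in2\pi\Q$ be arbitrary. Near a point $s$ with $f(s)>g(y,s)$, the function
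$\phi-\phi_y=d_y$ is subharmonic. Hence $\nu\geq n(y,\cdot)$ almost everywhere on the set of such
points. Likewise $\nu\leq n(y,\cdot)$ almost everywhere on the set where $f<g(y,\cdot)$. Thus, for
almost every $s$,
$$\big(f(s)-g(y,s)\big)\big(\nu(s)-n(y,s)\big)\geq0$$
for all $y\in2\pi\Q$, and by continuity for all real $y$. By Lemma \ref{lem:data}(iii) we can
choose $y$ with $g(y,s)+n(y,s)=f(s)+\nu(s)$. Then the two factors are opposite to each other, so
both vanish. This is \eqref{eq:limit}.
\end{proof}

\begin{proof}[Uniqueness]
Let $e$ be the difference of two solutions. Since the curves $\Gamma_s$ are non-decreasing,
$e\,|D|e\leq0$ almost everywhere. As $e$ is continuous with compact support and $|D|e\in L^1$,
mollification shows that
$$\big\||D|^{\frac12}e\big\|^2_{L^2}=\int_\R e\,|D|e\leq0.$$
Hence $e=0$.
\end{proof}

\begin{remark}
For constant data the solution is $f_{t,x}(s)=(x+(2s-\rho_0-k_0)t)\,G(s)$. Then
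\eqref{eq:saturate} gives $\rl=\rho_0$, as it must.
\end{remark}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:long} and Corollary \ref{cor:large}}
\label{sect:proofs}
We begin with Theorem \ref{thm:long}(i), since it is needed for Theorem \ref{thm:main}.

\begin{proof}[Maximum principle]
Let $t_\eps$ be arbitrary times and apply Proposition \ref{prop:space}. The limits
$d_I=|I||\eta|+\cP f_I$ and $d_J=|J||\eta|+\cP f_J$ have subharmonic extensions to $\C$, whose sum
is $\ell$. So both are continuous. For $\rho\geq0$ let $G_\rho$ and $N_\rho$ denote the functions of
Section \ref{sect:data} for the constants $(\rho,0)$, and let
$$h_\rho=d_I-|I|\big(|\eta|+\cP G_\rho\big),\qquad
\mathcal U_\rho=(\C\setminus\R)\cup(-\rho,0).$$
The function $|\eta|+\cP G_\rho$ is harmonic in $\mathcal U_\rho$ and vanishes on the complement,
and $h_\rho\to0$ at infinity.

For $\rho=R$, the function $h_\rho$ is subharmonic in $\mathcal U_\rho$ and vanishes on the
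boundary. Hence $f_I\leq|I|G_R$, and by \eqref{eq:saturate} the mass on $I$ tends to a limit of at
most $R|I|$.

If $k_0=0$ and $\rho=\essinf\rho_0$, then $\ell$ is harmonic in $\mathcal U_\rho$. So $d_I=\ell-d_J$
and $h_\rho$ are superharmonic there, and $h_\rho\geq0$ on the boundary. Hence $f_I\geq|I|G_\rho$,
which gives the lower bound.
\end{proof}

\begin{proof}[Convergence]
We prove Theorem \ref{thm:main}. Existence and uniqueness of $f_{t,x}$ were shown in Theorem
\ref{thm:limit}. Let $(t_\eps,x_\eps,x'_\eps)\to(t,x,x')$ along a sequence $\eps\to0$. It suffices to
treat the case $0\leq x'_\eps-x_\eps\leq2\pi$. We apply Proposition \ref{prop:space} to
$I_\eps=[x_\eps,x'_\eps]$, and Lemma \ref{lem:axis} and \eqref{eq:phi} to its endpoints. Along a
subsequence this yields
$$|I|\eta+\cP f_I=\big|\,|I|\eta+\cP(f_{t,x'}-f_{t,x})\big|\quad\text{in }\C_+.$$
If $|I|>0$, the harmonic function inside the modulus has no zeros, and it is positive for large
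$\eta$. If $|I|=0$, it vanishes. In both cases
\begin{equation}\label{eq:fI}
f_I=f_{t,x'}-f_{t,x}.
\end{equation}
Consequently,
$$\int_{I_\eps}|u^\eps(t_\eps)|^2\to\frac2\pi\int_\R(f_{t,x'}-f_{t,x})\frac{ds}{|s|}.$$
The limit does not depend on the subsequence. Since the approximating points were arbitrary, it is
continuous in $(t,x,x')$ and the convergence is locally uniform. By Theorem \ref{thm:long}(i) the
limit lies between $0$ and $R(x'-x)$. So \eqref{eq:rho} defines a function with $0\leq\rl\leq R$.
\end{proof}

\begin{proof}[Relaxation]
We prove Theorem \ref{thm:long}(ii). The set $\cO=\{g_*>0\}$ is open and bounded. If it is empty,
then $\rho_0=0$ and there is nothing to prove. Put $b=n_*/g_*$ on $\cO$. Let $\mathcal H$ be the
Hilbert space of real $h\in H^{1/2}(\R)$ which vanish almost everywhere outside $\cO$ and satisfy
$\int_\cO bh^2<\infty$, with the inner product
$$(h,\tilde h)_{\mathcal H}=\int_\R|D|^{\frac12}h\,|D|^{\frac12}\tilde h+\int_\cO bh\tilde h.$$
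It embeds compactly into $L^3$. By Theorem \ref{thm:limit} it contains the functions $f_{t,x}$,
including $g_*=f_{0,2\pi}$. Since $|D|g_*=2\pi-n_*$,
\begin{equation}\label{eq:gstar}
(g_*,h)_{\mathcal H}=2\pi\int h\quad\text{for }h\in\mathcal H.
\end{equation}
Define $f^\sharp\in\mathcal H$ by $(f^\sharp,h)_{\mathcal H}=\int4sh(s)\,ds$, and let
$$e_{t,x}=f_{t,x}-tf^\sharp,\qquad\nu_{t,x}=x+4ts-|D|f_{t,x},\qquad
r_{t,x}=\nu_{t,x}-bf_{t,x}.$$
Then
\begin{equation}\label{eq:e}
(e_{t,x},h)_{\mathcal H}=\int_\cO(x-r_{t,x})h\quad\text{for }h\in\mathcal H.
\end{equation}
For almost every $s\in\cO$, the periodicity of $\Gamma_s$ implies that
\begin{equation}\label{eq:periodic}
r_{t,x}(s)\in\beta_s\big(f_{t,x}(s)/g_*(s)\big).
\end{equation}
Here $\beta_s$ is a $1$-periodic function of bounded variation with its jumps filled in. It depends
only on $\Gamma_s$, and $|\beta_s|\leq n_*(s)$. In particular, \eqref{eq:e} shows that $e_{t,x}$ is
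bounded in $\mathcal H$, uniformly in $t$.

We claim that $v=f^\sharp/g_*$ is a $C^1$ function on $\cO$ with isolated critical points. To see
this, let $\phi^\sharp=4\xi|\eta|+\cP f^\sharp\in H^1_\loc(\C)$. On the connected open set
$\mathcal U=(\C\setminus\R)\cup\cO$ we have $\ell>0$, and both $\phi^\sharp$ and $\ell$ solve
$\Delta\phi=2b(\xi)\phi\,\delta(\eta)$. Therefore $v=\phi^\sharp/\ell$ is a weak solution of
$$\operatorname{div}(\ell^2\nabla v)=0\quad\text{in }\mathcal U.$$
Since $\ell\in W^{1,3}_\loc$, elliptic regularity gives $v\in W^{2,3}_\loc\subset C^1$, and
$|\partial_{\overline z}\partial_zv|\leq c|\nabla\log\ell|\,|\partial_zv|$. By the similarity
principle for generalized analytic functions \cite[Chapter III]{Ve62}, $\partial_zv$ is locally the
product of a holomorphic function and a continuous function without zeros. The function $v$ is not
constant, because $\phi^\sharp$ grows quadratically and $\ell$ does not. So its critical points are
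isolated. As $v$ is even in $\eta$, the claim follows.

Let $|t|\to\infty$ along a sequence. After passing to a subsequence, $e_{t,x}$ converges weakly in
$\mathcal H$ and almost everywhere. We have $f_{t,x}/g_*=tv+e_{t,x}/g_*$. By the claim and the
Riemann--Lebesgue lemma, $\exp(2\pi ijf_{t,x}/g_*)$ tends weakly to zero on $\cO$ for each integer
$j\neq0$. So the Young measure of $f_{t,x}/g_*$ modulo one is Lebesgue measure at almost every
$s\in\cO$. Since $\beta_s$ has only countably many jumps, \eqref{eq:periodic} shows that $r_{t,x}$
converges weakly in $L^{3/2}(\cO)$ to $\int_0^1\beta_s$.

This limit depends neither on $x$ nor on the sequence. From \eqref{eq:e} and \eqref{eq:gstar} we
conclude that
$$f_{t,x'}-f_{t,x}\to\frac{x'-x}{2\pi}\,g_*\quad\text{in }L^3\text{ as }|t|\to\infty.$$
For $0\leq x'-x\leq2\pi$ the left hand side lies between $0$ and $g_*$, by \eqref{eq:fI}. Dominated
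convergence and Lemma \ref{lem:data}(ii) prove the assertion for each $I$. It is uniform in $I$
because $\rl$ is bounded.
\end{proof}

\begin{proof}[Oscillations]
We prove Theorem \ref{thm:long}(iii). Suppose that $u^\eps(t)$ converges in $L^2$ along a sequence.
The squared modulus of the limit is $\rl(t)\leq R$. The proof of \eqref{eq:upper} only uses
convergence in $L^1$ to a bounded limit, so it applies at time $t$, with $S=0$. Together with
\eqref{eq:fI} it gives
$$f_{t,x'}-f_{t,x}\leq\int_x^{x'}G_{\rl(t,y)}\,dy\quad\text{for }0\leq x'-x\leq2\pi.$$
By \eqref{eq:saturate}, both sides have the same integral against $ds/|s|$. So they are equal, and
hence $\nu_{t,x'}-\nu_{t,x}=\int_x^{x'}N_{\rl(t,y)}\,dy$. Thus, for almost every $s$, the curve
$\Gamma_s$ is traversed with velocity $(G_{\rl(t,y)}(s),N_{\rl(t,y)}(s))$ as $y$ runs through $\R$.

Since $\rho_0\in BV$ is not constant, there are $\delta>0$, a number $\sigma$ larger than the mean
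value of $\rho_0$, and an interval on which $\rho_0\geq\sigma+2\delta$. For
$-\sigma-\delta<s<-\sigma$, the curve $\Gamma_s$ therefore contains a horizontal segment of length
$a>0$ independent of $s$ and $t$. This segment is traversed while $y$ runs through an interval of
length at least $a/R$. On this interval $N_{\rl(t,y)}(s)=0$ almost everywhere, which means that
$\rl(t,y)\geq|s|>\sigma$. For large $|t|$ this contradicts part (ii).
\end{proof}

\begin{proof}[Large data]
With $\eps=B^{-2}$, the function $B^{-1}v_B(t/B^2)$ solves \eqref{eq:dnls} with datum $v_0$. So
Corollary \ref{cor:large} is a special case of Theorems \ref{thm:main} and \ref{thm:long}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:trace}}\label{app:trace}
Fix $\eps$ and let $m=\int_I|u(t)|^2$. We use Lemma \ref{lem:large_z} with $A=u(t)$ and $S=0$. It
shows that the entries of $e^{iz|I|/\eps}T_I$ are bounded on $\overline{\C_+}$. Their moduli are at
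most $1$ for $z>0$, and at most $|(T_I)_{11}|$ for $z<0$. So their logarithms are bounded by
$\eps^{-1}\cP F^\eps_I$. This proves the second inequality.

The function $a(z)=e^{iz|I|/\eps}(T_I)_{11}$ is entire in $z$. It satisfies $a(0)=1$, $|a|\geq1$ on
$(-\infty,0)$, $|a|\leq1$ on $(0,\infty)$, and
$$a(z)=e^{-im/2\eps}+O(|z|^{-\frac12})\quad\text{as }z\to\infty\text{ in }\overline{\C_+}.$$
The same is true if $u$ is replaced by $\tau u$ and $m$ by $\tau^2m$, uniformly for $0\leq\tau\leq1$.
By continuity in $\tau$, the argument of $a$ changes by exactly $-m/2\eps$ as $z$ moves from $0$ to
$-\infty$ along the real axis.

On the other hand, $a$ has finitely many zeros $\zeta_j$ in $\C_+$, and its canonical factorization
reads
$$a(z)=\prod_j\frac{1-z/\zeta_j}{1-z/\overline{\zeta_j}}\;
\exp\Big(\frac z{\pi i}\int_\R\frac{\log|a(s)|}{s(s-z)}\,ds\Big).$$
Along the negative axis, the $j$-th factor changes its argument by $-2\arg\zeta_j$, where
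$0<\arg\zeta_j<\pi$. The exponential is continuous and has no zeros on the closed left quadrant,
including the point $\infty$. So its change of argument can be computed along the imaginary axis, and
it equals $\frac1\pi\int\log|a(s)|\,ds/s$. We obtain
$$\frac m\eps=4\sum_j\arg\zeta_j+\frac2\pi\int_\R\big|\log|a(s)|\big|\frac{ds}{|s|},$$
which implies the first inequality.

\section{Two facts on subharmonic functions}\label{app:sub}
\begin{lemma}\label{lem:two}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $s_0\in\R$, $r>0$, and let
$d\geq0$ be continuous on the disc $B=\{|z-s_0|\leq4r\}$ and subharmonic in its interior. If
$\mathcal E\subset[s_0-r,s_0+r]$ has measure at least $r$, then
$$d(z)\leq(1-c_0)\sup_Bd+\sup_{\mathcal E}d\quad\text{for }|z-s_0|\leq r.$$
\end{lemma}
\begin{proof}
Let $B'$ be the disc of radius $r/2$ around $s_0+ir$. The harmonic measure of $\mathcal E$ in the upper
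half of $B$ is at least an absolute constant $c_1>0$ on $B'$. So
$d\leq(1-c_1)\sup_Bd+\sup_{\mathcal E}d$ on $B'$. The disc of radius $3r$ around $z$ contains $B'$ and
lies in $B$. The mean value inequality over this disc proves the claim with $c_0=c_1/36$.
\end{proof}

\begin{lemma}\label{lem:kato}
Let $h$ be locally bounded in $\C$, even in $\eta$ and harmonic off the real axis. If $\Delta|h|\geq0$ in
$\C$, then $\Delta h_\pm\geq0$ in $\C$.
\end{lemma}
\begin{proof}
A locally bounded subharmonic function belongs to $H^1_\loc$. Since $|\nabla h|=|\nabla|h||$ almost
everywhere and $h$ is even, we have $h\in H^1_\loc(\C)$. Let $0\leq\varphi\in C_0^\infty(\C)$ and
$\chi_\delta=\min\{h_+/\delta,1\}$. Testing $\Delta|h|\geq0$ with $\varphi\chi_\delta$ gives
$$0\geq\int\nabla|h|\cdot\nabla(\varphi\chi_\delta)\geq\int\chi_\delta\nabla h_+\cdot\nabla\varphi.$$
We let $\delta\to0$ to obtain $\Delta h_+\geq0$, and then apply this to $-h$.
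\end{proof}

\begin{thebibliography}{99}
\bibitem{BP22} H. Bahouri and G. Perelman, \emph{Global well-posedness for the derivative nonlinear
Schr\"odinger equation}, Invent. Math. 229 (2022), 639--688.

\bibitem{BP26} H. Bahouri and G. Perelman, \emph{Global well-posedness for the derivative nonlinear
Schr\"odinger equation on the circle}, arXiv:2609.10005 (2026).

\bibitem{DLT00} B. Desjardins, C.-K. Lin and T.-C. Tso, \emph{Semiclassical limit of the derivative
nonlinear Schr\"odinger equation}, Math. Models Methods Appl. Sci. 10 (2000), 261--285.

\bibitem{DM08} J. C. DiFranco and P. D. Miller, \emph{The semiclassical modified nonlinear Schr\"odinger
equation I: Modulation theory and spectral analysis}, Phys. D 237 (2008), 947--997.

\bibitem{DSY18} B. Doyon, H. Spohn and T. Yoshimura, \emph{A geometric viewpoint on generalized
hydrodynamics}, Nuclear Phys. B 926 (2018), 570--583.

\bibitem{Ge24} P. G\'erard, \emph{The zero dispersion limit for the Benjamin--Ono equation on the line},
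C. R. Math. Acad. Sci. Paris 362 (2024).

\bibitem{HKV23} B. Harrop-Griffiths, R. Killip and M. Vi\c{s}an, \emph{Large-data equicontinuity for the
derivative NLS}, Int. Math. Res. Not. (2023), arXiv:2106.13333.

\bibitem{He06} S. Herr, \emph{On the Cauchy problem for the derivative nonlinear Schr\"odinger equation with
periodic boundary condition}, Int. Math. Res. Not. (2006), arXiv:math/0512461.

\bibitem{Ho90} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, second edition,
Springer, 1990.

\bibitem{IK17} S. K. Ivanov and A. M. Kamchatnov, \emph{Riemann problem for the photon fluid: Self-steepening
effects}, Phys. Rev. A 96 (2017), 053844.

\bibitem{JLM99} S. Jin, C. D. Levermore and D. W. McLaughlin, \emph{The semiclassical limit of the defocusing
NLS hierarchy}, Comm. Pure Appl. Math. 52 (1999), 613--654.

\bibitem{KN78} D. J. Kaup and A. C. Newell, \emph{An exact solution for a derivative nonlinear Schr\"odinger
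equation}, J. Math. Phys. 19 (1978), 798--801.

\bibitem{KNV23} R. Killip, M. Ntekoume and M. Vi\c{s}an, \emph{On the well-posedness problem for the
derivative nonlinear Schr\"odinger equation}, Anal. PDE 16 (2023), 1245--1270.

\bibitem{Kr70} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables},
Mat. Sb. 81 (1970), 228--255.

\bibitem{LL83} P. D. Lax and C. D. Levermore, \emph{The small dispersion limit of the Korteweg--de Vries
equation I, II, III}, Comm. Pure Appl. Math. 36 (1983), 253--290, 571--593, 809--829.

\bibitem{Mo17} R. Mosincat, \emph{Global well-posedness of the derivative nonlinear Schr\"odinger equation with
periodic boundary condition in $H^{1/2}$}, J. Differential Equations 263 (2017), 4658--4722.

\bibitem{MO15} R. Mosincat and T. Oh, \emph{A remark on global well-posedness of the derivative nonlinear
Schr\"odinger equation on the circle}, C. R. Math. Acad. Sci. Paris 353 (2015), 837--841.

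\bibitem{Ve62} I. N. Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.

\bibitem{Ve87} S. Venakides, \emph{The zero dispersion limit of the Korteweg--de Vries equation with periodic
initial data}, Trans. Amer. Math. Soc. 301 (1987), 189--226.
\end{thebibliography}

\end{document}
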